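\documentclass[oneside]{amsart}
\usepackage{amssymb, amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\db}{\bar\partial}
\newcommand{\idd}{{\rm i}\partial\bar\partial}

\begin{document}

\title[INVARIANT SETS WITH POSITIVE NORMAL BUNDLE]
{ON INVARIANT SETS AND LAMINATIONS WITH POSITIVE NORMAL BUNDLE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in a compact K\"ahler manifold of dimension at least
three, the normal bundle cannot be leafwise positive on any compact
invariant set of a nonsingular codimension one holomorphic foliation
defined near that set, nor on a $C^2$ Levi-flat hypersurface. The
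K\"ahler hypothesis is shown to be necessary. We also prove that
laminations of ${\mathbb C}P^n$ of dimension greater than $n/2$ are
algebraic.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex manifold of dimension $n$ and let $M\subset X$ be
a nonempty compact set. We say that $M$ is a {\it lamination} of
dimension $m$ if it is covered by holomorphic charts
$U_j\subset B\times\C^{n-m}$, with $B$ a ball in $\C^m$, in which it is
parametrised by homeomorphisms
$$B\times K_j\longrightarrow M\cap U_j,\qquad (z,a)\mapsto (z,f_j(z,a)).$$
Here $K_j$ is a locally compact metric space, $f_j$ is holomorphic in
$z$, and two {\it plaques} $\{w=f_j(z,a)\}$ of different charts meet
along an open subset of each. The plaques glue together into leaves.
There are two classical examples with $m=n-1$:
\begin{enumerate}
\item[(a)] $M$ is invariant by a codimension one holomorphic foliation
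$\F$, defined and nonsingular on a neighbourhood of $M$;
\item[(b)] $M$ is a closed Levi-flat real hypersurface of class $C^2$.
\end{enumerate}

When $m=n-1$, the quotient of $TX\vert_M$ by the tangent bundle of the
leaves is a line bundle $N$, the {\it normal bundle}. It is holomorphic
along the leaves. An object on $M$ is {\it leafwise smooth} if all its
derivatives along the leaves exist and are continuous on $M$. Hermitian
metrics on $N$ will be leafwise smooth, and $\Theta$ will denote their
curvature along the leaves.

In \cite{Bru1}, Brunella proposed the positivity of $N$ as the reason
behind the theorems of Lins Neto \cite{Lin} and Siu \cite{Siu}, which
exclude sets of type (a) and smooth sets of type (b) from $\C P^n$,
$n\ge 3$. He proved that in a compact K\"ahler manifold of dimension
$n\ge 3$ a set of type (a) cannot be a real hypersurface of class
$C^{2,\alpha}$ if $N_\F$ is positive around it. This has been extended
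in three directions. Ohsawa \cite{Ohs} showed that, for real analytic
Levi-flat hypersurfaces, it is enough to assume $\Theta$ semipositive
of rank at least two. Biard and Iordan \cite{BI} treated $C^\infty$
Levi-flat hypersurfaces with $\Theta>0$. Adachi and Brinkschulte
\cite{AB} proved the main conjecture of \cite{Bru1}: there is no set of
type (a) when $\F$ is a singular foliation on the whole of $X$ and
$N_\F$ is ample on $X$. Their proof uses Kodaira's vanishing theorem on
$X$, and so it needs positivity far from $M$ too.

Our main result contains all these statements. Given a K\"ahler form
$\omega$, let $\lambda_1\le\dots\le\lambda_{n-1}$ be the eigenvalues of
$\Theta$ with respect to the restriction of $\omega$ to the leaves.
Consider the condition
\begin{equation}\tag{P}
\lambda_1+\dots+\lambda_{n-2}>0\qquad\text{at every point of }M.
\end{equation}
It holds if $\Theta$ is positive, or semipositive of rank at least two.
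For $n\ge 4$ it also allows negative eigenvalues.

\begin{theorem}\label{thm1}
Let $(X,\omega)$ be a compact connected K\"ahler manifold of dimension
$n\ge 3$, and let $M\subset X$ be a nonempty compact set of type
{\rm (a)} or {\rm (b)}. Then no hermitian metric on $N$ satisfies
{\rm (P)}. In particular, $N$ has no metric with positive curvature
along the leaves.
\end{theorem}

Thus the theorem of \cite{Bru1} holds for an {\it arbitrary} compact
invariant set, and nothing has to be assumed away from that set. For
Levi-flat hypersurfaces, the regularity drops from $C^\infty$ to $C^2$.

Contrary to what has been believed, the K\"ahler hypothesis cannot be
removed.

\begin{theorem}\label{thm2}
For every $n\ge 3$ there exist a compact connected complex manifold of
dimension $n$, a closed real analytic hypersurface $M$ in it, and a
nonsingular codimension one holomorphic foliation $\F$ on a
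neighbourhood of $M$, such that $M$ is invariant by $\F$ and $N_\F$ has
a metric of positive curvature on that neighbourhood.
\end{theorem}

This contradicts \cite[Th.~1.1]{Bri1} and the codimension one case of
\cite[Th.~1.1]{Bri2}, where nonexistence is asserted in every complex
manifold of dimension at least three. The examples are explicit, and we
shall indicate which step of those papers fails for them. None of their
results is used here.

Brunella also asked about laminations with no transverse regularity,
and pointed out that the problem was open already for hypersurface
laminations of $\C P^n$. We solve it in $\C P^n$, $n\ge 3$, and in
higher codimension too.

\begin{theorem}\label{thm3}
A lamination of dimension $m>n/2$ in $\C P^n$ consists of a single
leaf, which is a smooth algebraic subvariety.
\end{theorem}

In particular, for $n\ge 3$ no closed real hypersurface of $\C P^n$,
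even a merely topological one, is laminated by complex hypersurfaces.
Earlier results required some regularity: see \cite{CS} for Lipschitz
hypersurfaces and \cite{NW} for real analytic Levi-flat submanifolds.
Nontrivial laminations of dimension $m$ do exist in $\C P^{2m+1}$
\cite{FSW}, so only the case $n=2m$ is left undecided.

The proof of Theorem \ref{thm1} is by contradiction, and it begins and
ends as in \cite{Bru1}. In Section 2 we show that (P) makes
$X\setminus M$ convex enough to extend $\db$-closed $(0,1)$-forms. The
new step is in Section 3, where we prove that (P) forces the foliation
to be {\it transversely affine}. This is done on $M$ itself, by an
$L^2$ vanishing theorem along the leaves with respect to a conformal
transverse measure. Hodge symmetry and the maximum principle then give
the contradiction, in Section 4. Section 5, which is independent of the
others, contains the proof of Theorem \ref{thm3}. The examples are in
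the last Section.

\section{Convexity of the complement}

In this Section $(X,\omega)$ is a compact connected K\"ahler manifold
of dimension $n\ge 3$, and $M$ is any lamination of dimension $n-1$
whose normal bundle has a metric satisfying (P). We shall prove:

\begin{proposition}\label{prop1}
Every smooth $\db$-closed $(0,1)$-form defined on a neighbourhood $U$
of $M$ coincides, on a smaller neighbourhood, with a smooth
$\db$-closed $(0,1)$-form defined on $X$.
\end{proposition}

Denote by $\mathcal P$ the set of real $(1,1)$-forms, at points of $X$,
whose trace on every complex $(n-2)$-plane is positive. At each point
it is an open convex cone, stable under addition of semipositive forms.
Condition (P) says that $\Theta$ has positive trace on every
$(n-2)$-plane tangent to the leaves.

We shall use the following theorem of Grauert and Riemenschneider
\cite{GR}. Let $\Omega$ be a relatively compact domain with nonempty
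smooth boundary in a K\"ahler manifold $X$. Suppose that
$\partial\Omega$ is {\it hyper-$q$-convex}, that is, its Levi form has
positive trace on every complex $q$-plane tangent to it. Then
$H^\nu(\Omega,K_X)=0$ for $\nu\ge q$. For $q=n-2$, Serre duality gives
\begin{equation}\label{GR}
H^2_{\rm cpt}(\Omega,{\mathcal O})=0 .
\end{equation}

We may assume $U\ne X$, and we look for such an $\Omega$ between
$X\setminus U$ and $X\setminus M$. The construction is a glueing of
Richberg type, adapted from \cite{Bru2}, where the case of a
holomorphic foliation with positive normal bundle is treated.

Take finitely many charts $U_j$, and open sets
$V_j\Subset V_j'\Subset U_j$ such that the $V_j$ cover $M$. Let
$A_j\subset K_j$ be the compact set of those $a$ whose plaque meets
$\overline{V_j'}$. Let $e^{-\chi_j(z,a)}$ be the squared norm of the
class of $\partial/\partial w$ in $N$, at the point $(z,f_j(z,a))$. For
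$a\in A_j$ define on $U_j\setminus M$ the smooth function
$$\psi_{j,a}(z,w)=\chi_j(z,a)-\log|\zeta|^2+C|\zeta|^2,
\qquad \zeta=w-f_j(z,a).$$
Multiplying $\omega$ by a suitable positive continuous function, we get
a continuous hermitian metric on $X$ which induces the given metric on
$N$. Let $\delta$ be the distance from $M$ in this metric, and set
$\psi_0=-2\log\delta$. We need three properties.

{\bf (1)} For suitable $C,r>0$, the values of $\idd\psi_{j,a}$ on
$(\overline{V_j'}\setminus M)\cap\{|\zeta|\le r\}$ stay in a compact
subset of $\mathcal P$, independent of $j$ and $a$.

Indeed, $\idd\psi_{j,a}=\idd\chi_j(\cdot,a)+C\,{\rm i}\,d\zeta\wedge
d\bar\zeta$, and the right hand side is continuous on
$\overline{V_j'}\times A_j$. Consider the compact set where $\zeta=0$.
There the first term restricts to $\Theta$ on $\ker d\zeta$. Hence it
has positive trace on the $(n-2)$-planes contained in $\ker d\zeta$,
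and on those close to them. On the remaining planes the trace of
${\rm i}\,d\zeta\wedge d\bar\zeta$ has a positive lower bound. So it
suffices to take $C$ large, and then $r$ small.

{\bf (2)} $\psi_{j,a}(p)\le\psi_0(p)+o(1)$ as $\delta(p)\to 0$,
uniformly in $p\in\overline{V_j'}\setminus M$ and $a\in A_j$.

Indeed, as $\zeta(p)\to 0$ the distance from $p$ to the plaque $a$ is
$(1+o(1))e^{-\chi_j/2}|\zeta|$, uniformly, and this distance is at
least $\delta(p)$. Where $|\zeta|$ is bounded away from zero,
$\psi_{j,a}$ is bounded, whereas $\psi_0\to+\infty$.

{\bf (3)} If $p\in V_j\setminus M$ is close to $M$, there is $a\in A_j$
with $|\zeta(p)|<r$ and $\psi_{j,a}(p)=\psi_0(p)+o(1)$.

It suffices to take the plaque through a point of $M$ nearest to $p$.

Choose smooth functions $\tau_j:X\to[-1,0]$, equal to $0$ on $V_j$ and
to $-1$ outside $V_j'$. By (1), we may fix $\varepsilon\in(0,1)$ so
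that the functions $u_{j,a}=\psi_{j,a}+\varepsilon\tau_j$ have Levi
form in $\mathcal P$ on $W_{j,a}=(V_j'\setminus M)\cap\{|\zeta|<r\}$.
By (2) and (3), if $T$ is large then $\{\psi_0\ge T\}\subset U$, and at
each point $p\notin M$ of this set:
\begin{enumerate}
\item[(i)] $u_{j,a}(p)<\psi_0(p)+\varepsilon/8$ whenever $p\in W_{j,a}$;
\item[(ii)] $u_{j,a}(p)<\psi_0(p)-3\varepsilon/4$ whenever
$p\in\partial W_{j,a}$;
\item[(iii)] $u_{j,a}(p)>\psi_0(p)-\varepsilon/8$ for some $(j,a)$ with
$p\in W_{j,a}$.
\end{enumerate}
On the compact set $\{T\le\psi_0\le T+3\}$, finitely many pairs $(j,a)$
suffice for (iii). Let $\psi$ be the regularised maximum
\cite[I.5.18]{Dem}, with parameter $\varepsilon/8$, of these finitely
many functions, each one taken on its own domain $W_{j,a}$. By (ii) and
(iii), a function does not contribute near the boundary of its domain.
Hence $\psi$ is smooth on $S=\{T<\psi_0<T+3\}$, and
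$|\psi-\psi_0|<1/4$ there. Its Levi form is a convex combination of the
forms $\idd u_{j,a}$ plus a semipositive form, so it belongs to
$\mathcal P$.

Take a regular value $c\in(T+1,T+2)$ of $\psi$ and set
$$\Omega=\{\psi_0\le T\}\cup\{p\in S\ \vert\ \psi(p)<c\}.$$
This is an open set with $X\setminus U\subset\Omega\Subset X\setminus
M$. Its boundary $\{\psi=c\}$ is smooth and hyper-$(n-2)$-convex, so
\eqref{GR} holds on each of its components.

Now let $\beta$ be a $\db$-closed $(0,1)$-form on $U$. Let $\chi$ be a
smooth function with compact support in $U$, equal to $1$ near
$X\setminus\Omega$. The form $\db(\chi\beta)$ has compact support in
$\Omega$, hence it is equal to $\db\xi$ for a smooth form $\xi$ with
compact support in $\Omega$. Then $\chi\beta-\xi$ is the required
extension, and Proposition \ref{prop1} is proved.

\section{The transverse affine structure}

In this Section $X$ is any complex manifold of dimension $n\ge 3$. The
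set $M$ is either of type (b), or of type (a) and {\it minimal}, that
is without proper nonempty closed invariant subsets.

Fix a finite atlas $\{U_j\}$ as follows. In case (a),
$U_j=B\times T_j$ is a foliated chart, $T_j$ is a disc, $f_j(z,a)=a$,
and $K_j$ is a nonempty closed subset of $T_j$. In case (b) we use the
theorem of Barrett and Forn\ae ss \cite{BF}: the Levi foliation of a
$C^2$ Levi-flat hypersurface is of class $C^2$. So we may take for
$T_j=K_j$ an interval, with $f_j$ of class $C^2$ and
$\partial f_j/\partial a\ne 0$.

In both cases the transverse coordinates are locally related by
$a_j=\gamma(a_k)$, where $\gamma$ is a biholomorphism in case (a) and a
$C^2$ diffeomorphism in case (b). Compositions of such maps are called
{\it holonomy maps}. The class $e_j$ of $\partial/\partial a_j$ is a
frame of $N$, holomorphic along the leaves, and $e_k=\gamma'e_j$. Thus
$N$ and $N^*$ are flat along the leaves. Writing
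$\|e_j\|^2=e^{-\varphi_j}$, we have
\begin{equation}\label{phi}
\varphi_j-\varphi_k=\log|\gamma'|^2,\qquad \Theta=\idd\varphi_j .
\end{equation}
Here and in the rest of the Section, $d$, $\partial$ and $\db$ act
along the leaves. Note that $\theta=d\varphi_j$ is a globally defined
leafwise 1-form.

\begin{proposition}\label{prop2}
Suppose that {\rm (P)} holds with respect to some leafwise smooth
K\"ahler metric $\omega$ on the leaves. Then $M$ can be covered by
charts whose changes of transverse coordinates are affine near every
point of $M$.
\end{proposition}

The obstruction is the cocycle $\gamma''/\gamma'$, with values in
$N^*$. Its holomorphic cohomology class is the Baum-Bott class, which
in \cite{AB} is killed by Kodaira's theorem. We shall first trivialise
the cocycle by measurable functions, and then show that they are
regular.

We begin with a transverse measure. The construction is the one of
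Patterson and Sullivan \cite{Pat}, \cite{Sul}, with the volume around
$M$ in place of a Poincar\'e series. The bound $\alpha\le 2$ will be
essential.

\begin{lemma}\label{measure}
There exist $\alpha\in[0,2]$ and Radon measures $\mu_j$ on $T_j$, with
support $K_j$, such that $\gamma^*\mu_j=|\gamma'|^\alpha\mu_k$ for
every change of coordinates $a_j=\gamma(a_k)$.
\end{lemma}

\begin{proof}
In case (b) take the Lebesgue measure and $\alpha=1$. In case (a) it is
enough to find such measures carried by $K_j$ and not all zero: their
supports define a closed invariant set, which is $M$ by minimality. If
$M$ has positive volume, take the restriction of the area to $K_j$ and
$\alpha=2$.

Suppose that $M$ has zero volume. Let $\delta$ be the distance from $M$
in some riemannian metric, and let $U$ be a relatively compact
neighbourhood of $M$ on which $\delta<1$. Set
$$b=\sup\Big\{s\ \Big\vert\ \int_U\delta^{-s}<\infty\Big\}.$$
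Clearly $b\ge 0$. Also $b\le 2$, because $M$ contains a plaque, which
has real codimension two.

Define inductively a sequence $t_1=1$, $t_{\nu+1}\ge 2t_\nu$, and a
continuous function $\ell:(0,\infty)\to[1,\infty)$, equal to $1$ on
$(0,1]$ and to a constant multiple of $t^{1/\nu}$ on
$[t_\nu,t_{\nu+1}]$. Since $\int_U\delta^{-b-1/\nu}=\infty$, we may
choose $t_{\nu+1}$ so large that the integral of
$\delta^{-b}\ell(1/\delta)$ over $U\cap\{t_\nu\le 1/\delta<t_{\nu+1}\}$
is at least $1$. As $t\to\infty$, $\ell(t)$ grows more slowly than any
positive power of $t$, and $\ell(ct)/\ell(t)\to 1$ locally uniformly in
$c>0$. Hence $I(s)=\int_U\delta^{-s}\ell(1/\delta)$ is finite for
$s<b$, and it tends to infinity as $s\uparrow b$.

Let $\delta_j$ be the euclidean distance from $K_j$ in $T_j$, and set
$$\mu_{j,s}=I(s)^{-1}\,\delta_j^{-s}\,\ell(1/\delta_j)\cdot{\rm area}.$$
On compact subsets of $U_j$ the functions $\delta(z,w)$ and
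$\delta_j(w)$ are comparable. Therefore, as $s\uparrow b$, these
measures are locally bounded, and the sum of their masses on suitable
compact subsets of the $T_j$ stays away from zero. They tend to zero
locally outside $K_j$. Along some sequence $s\uparrow b$ they thus
converge weakly to measures $\mu_j$, carried by $K_j$ and not all zero.

Finally, $\delta_j(\gamma(a))/\delta_k(a)\to|\gamma'(a_0)|$ as
$a\notin K_k$ tends to $a_0\in K_k$, because $\gamma$ is conformal and
locally maps $K_k$ onto $K_j$. So the density of $\gamma^*\mu_{j,s}$
with respect to $\mu_{k,s}$ tends to $|\gamma'(a_0)|^{2-b}$ as
$(a,s)\to(a_0,b)$. The Lemma follows, with $\alpha=2-b$.
\end{proof}

Set $\sigma=1-\alpha/2\ge 0$. If $u=u_j\otimes e_j^*$ is a leafwise
form with values in $N^*$, then $u_k=\gamma'u_j$. By \eqref{phi} and
Lemma \ref{measure}, the measures
$$|u_j|^2_\omega\,e^{\sigma\varphi_j}\,dV_\omega\,d\mu_j$$
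agree on overlaps, $dV_\omega$ being the volume of the plaques. Let
$\|u\|^2$ be the total mass of the resulting measure on $M$, and let
$L^2$ be the corresponding Hilbert space of measurable forms.
Derivatives of such forms are taken in the sense of distributions on
almost every plaque.

\begin{lemma}\label{vanishing}
Let $\beta$ be a leafwise smooth $1$-form with values in $N^*$, with
$d\beta=0$. Then $\beta=dv$ for some section $v\in L^2$ of $N^*$.
\end{lemma}

\begin{proof}
Take formal adjoints on each plaque with respect to $\omega$ and the
weight $e^{\sigma\varphi_j}$. They do not depend on the chart. By a
partition of unity and Fubini's theorem, they are adjoints also for the
global scalar product, on leafwise smooth forms.

Since $\sigma$ may vanish, we use a twist, as Donnelly-Fefferman
\cite{DF} and Gromov \cite{Gro} do for K\"ahler forms with a bounded
primitive. For $t>0$, the weight $e^{(\sigma+t)\varphi_j}$ on a plaque
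has curvature $-(\sigma+t)\Theta$. Write the Bochner-Kodaira-Nakano
identity \cite[VII.1]{Dem} for this weight, and conjugate it by
$e^{t\varphi_j/2}$. We obtain
$$\db_t\db_t^*+\db_t^*\db_t=D_tD_t^*+D_t^*D_t-(\sigma+t)[\Theta,\Lambda],$$
where the adjoints are those just defined, and
$$\db_t=\db-\tfrac t2\,\theta^{0,1}\wedge\cdot\ ,\qquad
D_t=\partial+(\sigma+\tfrac t2)\,\theta^{1,0}\wedge\cdot\ .$$
All these operators are globally defined on $M$, although
$e^{t\varphi_j/2}$ is not.

On forms of type $(1,0)$ or $(0,1)$ the eigenvalues of
$-[\Theta,\Lambda]$ are the sums $\sum_{i\ne l}\lambda_i$. By (P) they
are bounded below by some $c>0$. For a leafwise smooth $u$ of one of
these types we thus get
$$ct\|u\|^2\le\|\db_tu\|^2+\|\db_t^*u\|^2\le
2\|\db u\|^2+2\|\db^*u\|^2+C_0t^2\|u\|^2,$$
where $C_0$ depends only on $\sup|\theta|$. Fixing $t$ small, we find
\begin{equation}\label{estimate}
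\|u\|^2\le C^2\big(\|\db u\|^2+\|\db^*u\|^2\big).
\end{equation}

This extends to every $u\in L^2$ of the same types with
$\db u,\db^*u\in L^2$, because leafwise smooth forms are dense in the
graph norm. To see this, reduce to $u$ with compact support in a chart,
and convolve in the variable $z$. By Friedrichs' lemma, whose constants
are locally uniform in $a$, and by dominated convergence, the
convolutions tend to $u$ in the graph norm. Then, for a fixed kernel,
approximate $u$ in $L^2$ by continuous forms before convolving.

We have $\db\beta^{0,1}=0$. Given a leafwise smooth $(0,1)$-form $u$,
let $u_1$ be its orthogonal projection on $\ker\db\subset L^2$. Then
$\db^*(u-u_1)=0$, and \eqref{estimate} applied to $u_1$ gives
$$|\langle\beta^{0,1},u\rangle|=|\langle\beta^{0,1},u_1\rangle|
\le C\,\|\beta^{0,1}\|\,\|\db^*u\| .$$
By the Riesz theorem there exists $v\in L^2$ with $\db v=\beta^{0,1}$.
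The interior elliptic estimate for $\db$ on the plaques, integrated
with respect to $\mu_j$, shows that $\partial v\in L^2$. Now
$\beta^{1,0}-\partial v$ is a $(1,0)$-form in $L^2$, and its $\db$ is
$\db\beta^{1,0}+\partial\beta^{0,1}=0$. Its $\db^*$ vanishes for degree
reasons. By \eqref{estimate} it is zero, and so $\beta=dv$.
\end{proof}

The regularity of the solution will come from contractions in the
holonomy.

\begin{lemma}\label{contraction}
Every $a_0\in K_j$ has a neighbourhood $D$ in $T_j$ on which there are
injective holonomy maps $h_\nu$, $\nu\ge 1$, with values in a fixed
compact subset of $\bigsqcup T_k$, such that $|h_\nu'|\le 2^{-\nu}$ and
$h_\nu''/h_\nu'$ converges uniformly on $D$.
\end{lemma}

\begin{proof}
By (P) the trace of $\Theta$ is positive, so $\varphi_j$ has no local
maximum on any plaque. Hence every point of $M$ is the origin of a path
in a plaque along which $\int\theta>0$. By continuity and compactness,
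these integrals can be bounded below by a positive constant. By
concatenation, every $x\in M$ is the origin of leafwise paths with
$\int\theta$ arbitrarily large.

Take open sets $V_k\Subset U_k$ covering $M$. If a leafwise path goes
from $x\in U_j$ to $y\in V_k$, then by \eqref{phi} the derivative of
its holonomy $g$ at $a_j(x)$ satisfies
$$|g'|^2=\exp\Big(\varphi_k(y)-\varphi_j(x)-\int\theta\Big),$$
and $\varphi_k$ is bounded on $M\cap V_k$. Let $Q\subset\bigsqcup K_k$
be a compact set whose relative interior contains $a_0$ and all the
sets $a_k(M\cap\overline{V_k})$. We have shown that each point of $Q$
is sent to the relative interior of $Q$ by a holonomy map with
$|g'|<1/2$.

By compactness there exist $r,C>0$ with the following property. For
every $a\in Q$, some holonomy map $g$ is defined and injective on the
disc (or interval) $D(a,r)$, and satisfies there
$$g(a)\in Q,\qquad |g'|\le 1/2,\qquad |g''/g'|\le C.$$
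We take $r$ so small that the $r$-neighbourhood of $Q$ is relatively
compact in $\bigsqcup T_k$. Since $g(D(a,r))\subset D(g(a),r)$, we can
compose such maps indefinitely, starting from $D=D(a_0,r)$. Set
$h_0={\rm id}$ and $h_\nu=g_\nu\circ h_{\nu-1}$. Then
$|h_\nu'|\le 2^{-\nu}$, and
$$\frac{h_\nu''}{h_\nu'}=\sum_{i=1}^\nu
\Big(\frac{g_i''}{g_i'}\circ h_{i-1}\Big)h_{i-1}'$$
converges uniformly.
\end{proof}

We can now prove Proposition \ref{prop2}. The sections
$n_{jk}=(\gamma''/\gamma')\,e_k^*$ of $N^*$ over $M\cap U_j\cap U_k$
are continuous and satisfy $dn_{jk}=0$. By the chain rule they form an
additive cocycle. A partition of unity gives leafwise smooth sections
$s_j$ with $s_k-s_j=n_{jk}$, and then $\beta=ds_j$ is a global closed
form. Let $v$ be given by Lemma \ref{vanishing}. Since $d(s_j-v)=0$ on
almost every plaque, we have $s_j-v=v_j(a_j)\,e_j^*$ with
$v_j\in L^2_{\rm loc}(\mu_j)$. These functions satisfy
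\begin{equation}\label{connection}
v_j=(v_k\circ h)\,h'+\frac{h''}{h'}\qquad\mu_j\text{-almost everywhere}
\end{equation}
for every change of coordinates $a_k=h(a_j)$. Since the changes of
coordinates preserve null sets, \eqref{connection} holds for every
holonomy map $h$.

The next argument is in the spirit of Liv\v sic's regularity theorem.
Apply \eqref{connection} to the maps $h_\nu:D\to T_k$ of Lemma
\ref{contraction}; passing to a subsequence, we may assume that $k$ is
fixed. By Lemma \ref{measure} and $\alpha\le 2$,
$$\int_D\Big|v_j-\frac{h_\nu''}{h_\nu'}\Big|^2d\mu_j
=\int_D|v_k\circ h_\nu|^2\,|h_\nu'|^2\,d\mu_j
\le 2^{-\nu(2-\alpha)}\int_{h_\nu(D)}|v_k|^2\,d\mu_k .$$
The right hand side tends to zero. This is clear if $\alpha<2$. If
$\alpha=2$, it follows from $\mu_k(h_\nu(D))\le 4^{-\nu}\mu_j(D)$ and
the absolute continuity of the integral. Hence $v_j$ coincides almost
everywhere on $D$ with $\lim h_\nu''/h_\nu'$. This limit is holomorphic
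in case (a), and real and continuous in case (b).

Around $a_0$, choose a new transverse coordinate $t$ such that $t''/t'$
is equal to this limit. Let $t$ on $T_j$ and $\tilde t$ on $T_k$ be two
such coordinates. By \eqref{connection},
$$\frac{(t\circ\gamma)''}{(t\circ\gamma)'}=\frac{\tilde t''}{\tilde t'}$$
holds $\mu_k$-almost everywhere on the common domain. By continuity it
holds at every point of $K_k$ in that domain. In case (b) this means
that $t\circ\gamma$ is locally an affine function of $\tilde t$.

In case (a) the identity principle gives the same conclusion near
$K_k$, provided that $K_k$ has no isolated point. Suppose that it has
one. The nonisolated plaques form a proper closed invariant subset of
$M$, which is empty by minimality. So $M$ is a compact complex
hypersurface. On it $\Theta=d({\rm i}\theta^{0,1})$ is exact, whereas
$\int_M\Theta\wedge\omega^{n-2}>0$ by (P). This contradicts Stokes'
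theorem, and Proposition \ref{prop2} is proved.

\section{End of proof}

Let $X$ and $M$ be as in Theorem \ref{thm1}, and suppose that (P)
holds. In case (a) we replace $M$ by a minimal subset, which exists by
Zorn's lemma and on which (P) still holds. From here on we follow
\cite[\S 3]{Bru1}. For related arguments on transversely affine
Levi-flats in surfaces, see \cite{Can} and \cite{ABi}.

Use the charts given by Proposition \ref{prop2}. By \eqref{phi}, the
differences $\varphi_j-\varphi_k$ are now locally constant on $M$, and
not only along the leaves. They define a class in the \v Cech
cohomology group $H^1(M,\R)$, which is the direct limit of the groups
$H^1(U,\R)$ over the neighbourhoods $U$ of $M$. Hence, after refining
the covering, there is a real closed 1-form $\beta$ on some $U$, with
smooth local primitives $b_j$ such that
$$b_j-b_k=\varphi_j-\varphi_k\qquad\text{on }M\cap U_j\cap U_k .$$

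The form $\beta^{0,1}=\db b_j$ is $\db$-closed on $U$. By Proposition
\ref{prop1} and the Hodge decomposition on $X$, near $M$ we have
$$\db b_j=\overline\eta+\db\Phi,\qquad \eta\in\Omega^1(X),\quad
\Phi\in C^\infty(X).$$
Since $\partial\overline\eta=0$ and $b_j$ is real, it follows that
$\idd b_j=\idd\,{\rm Re}\,\Phi$ near $M$. Therefore
$$\Psi=\varphi_j-b_j+{\rm Re}\,\Phi$$
is a well defined leafwise smooth function on $M$, and
$\idd\Psi=\Theta$ along the leaves. At a maximum point of $\Psi$ on $M$
we get $\Theta\le 0$, against (P). This proves Theorem \ref{thm1}.

\begin{remark}{\rm The theorem of \cite{AB} follows at once. If $N_\F$
is ample then $X$ is projective, and the closure of a leaf which does
not accumulate to the singular set would be a set of type (a) with
$\Theta>0$.}
\end{remark}

\section{Laminations in projective spaces}

Here we prove Theorem \ref{thm3}. The model is the connectedness
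theorem of Fulton and Hansen \cite{FH}, which implies that an immersion
into $\C P^n$ of a connected projective manifold of dimension $m>n/2$
is an embedding. We show that a form of it survives for a noncompact
leaf. Convexity properties of the distance in $\C P^n$ go back to Barth
\cite{Bar}, and Morse theory was applied to Levi-flat submanifolds in
\cite{NW}. The deformation of paths below is of a kind familiar in
min-max theory without compactness \cite{FG}.

Let $M\subset\C P^n$ be a lamination of dimension $m>n/2$, and let $L$
be a leaf. Give $L$ its manifold topology and the K\"ahler metric
induced by the Fubini-Study one. This metric is complete, because $M$
is compact. On $\C P^n\times\C P^n$ consider the function
$$u([x],[y])=\log\frac{|x|^2|y|^2}{|x\wedge y|^2}
=-2\log\sin{\rm dist}([x],[y])\ \in[0,+\infty],$$
the diameter of $\C P^n$ being $\pi/2$. We restrict it to
$\Sigma=L\times L$, and denote by $H$ its riemannian Hessian on
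$\Sigma$.

\begin{lemma}\label{hessian}
Given $0<b_0<b_1<\infty$, there is $\kappa>0$ such that $H$ has at
least two eigenvalues greater than $\kappa$ at every point of
$\Sigma\cap\{b_0\le u\le b_1\}$.
\end{lemma}

\begin{proof}
At a point where $0<u<\infty$, choose unit representatives $x,y$ with
$\langle x,y\rangle=c\in(0,1)$, and let $\Pi$ be their span. Tangent
vectors to $\C P^n\times\C P^n$ are pairs
$(\xi,\eta)\in x^\perp\times y^\perp$. Those of the form
$$(\xi_0+\zeta,\ \eta_0+\zeta),\qquad \xi_0\in\Pi\cap x^\perp,\quad
\eta_0\in\Pi\cap y^\perp,\quad\zeta\in\Pi^\perp,$$
form a subspace of dimension $n+1$. Along such a vector, the component
of the derivative of $x\wedge y$ orthogonal to $x\wedge y$ is
$(x-y)\wedge\zeta$. So the Levi form of $u$ takes the value
$$|\xi_0|^2+|\eta_0|^2+2|\zeta|^2-\frac{2-2c}{1-c^2}\,|\zeta|^2
=|\xi_0|^2+|\eta_0|^2+\frac{2c}{1+c}\,|\zeta|^2 ,$$
and it is positive definite on that subspace.

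The subspace meets $T\Sigma$ in complex dimension at least
$2m+1-n\ge 2$. Since $\Sigma$ is K\"ahler, there is therefore a complex
2-plane on which $H(v,v)+H(Jv,Jv)>0$ for $v\ne 0$. A real subspace $E$
of this plane on which $H\le 0$ satisfies $E\cap JE=0$, so it has real
dimension at most two. Hence $H$ has at least two positive eigenvalues.

The same argument applies to the product of any two leaves. The
eigenvalues are continuous on the compact set
$(M\times M)\cap\{b_0\le u\le b_1\}$, and this gives $\kappa$.
\end{proof}

\begin{lemma}\label{connected}
For every $c>0$, the set $\Sigma\cap\{u>c\}$ is path connected.
\end{lemma}

\begin{proof}
The set $\{u=0\}$ is defined by $\langle x,y\rangle=0$. It is a complex
analytic subset of the connected manifold $L\times L^{\rm conj}$, where
the second factor has the conjugate complex structure, and it misses
the diagonal. So its complement is connected.

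Take $p,q\in\Sigma\cap\{u>c\}$. Let $c_*$ be the supremum of
$\min u\circ\gamma$ over all continuous paths $\gamma:[0,1]\to\Sigma$
from $p$ to $q$. We have just seen that $c_*>0$. Suppose by
contradiction that $c_*\le c$. Choose $b$ and $b_1$ with
$c_*<b<b_1<\min\{u(p),u(q)\}$, and let $\kappa$ be given by Lemma
\ref{hessian} with $b_0=c_*/2$.

Let $\tau>0$, and let $\gamma$ be a path from $p$ to $q$ with
$u\circ\gamma>b_0$. We claim that there is a continuous field of unit
vectors $e(t)\in T_{\gamma(t)}\Sigma$ such that
\begin{equation}\label{field}
H(e,e)>\kappa\quad\text{and}\quad du(e)>-\tau^2
\qquad\text{whenever }u(\gamma(t))\le b_1 .
\end{equation}

We use twice an elementary fact. In a bundle of manifolds over $[0,1]$,
an open subset whose fibres are nonempty and connected has a continuous
section. Indeed, local sections exist, and two of them can be joined
over a short interval by following a path in one fibre.

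At a point where $b_0\le u\le b_1$, the real 2-planes on which
$H-\kappa|\cdot|^2$ is positive definite form a nonempty set. This set
is connected: by shrinking the components along the nonpositive
eigenspaces, it deformation retracts onto the Grassmannian of
unoriented 2-planes in the sum of the positive eigenspaces. Imposing no
condition where $u(\gamma(t))>b_1$, we get a continuous field of
2-planes $E(t)$ along $\gamma$. Next, the condition $du(e)>-\tau^2$
cuts out of the unit circle of $E(t)$ a nonempty open arc, or the whole
circle. A second application of the same fact gives \eqref{field}.

Let $\chi:[0,\infty]\to[0,1]$ be continuous, equal to $1$ on $[0,b]$
and to $0$ on $[b_1,\infty]$. Define a new path from $p$ to $q$ by
$$\tilde\gamma(t)=\exp_{\gamma(t)}\big(\tau\,\chi(u(\gamma(t)))\,e(t)\big).$$
By compactness of $M\times M$, the covariant derivatives of $u$ on
$\Sigma$ are bounded where $u\le b_1$. Hence the following two
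estimates hold for a small $\tau$ {\it independent of $\gamma$}. Where
$u(\gamma(t))\le b$, Taylor's formula and \eqref{field} give
$$u(\tilde\gamma(t))\ge u(\gamma(t))-\tau^3+\tfrac\kappa2\tau^2-C\tau^3
\ge u(\gamma(t))+\tfrac\kappa4\tau^2 .$$
Where $u(\gamma(t))\ge b$, we have $u(\tilde\gamma(t))>(b+c_*)/2$,
because points move by at most $\tau$.

Fix such a $\tau$, and choose $\gamma$ with
$\min u\circ\gamma>\max\{b_0,\,c_*-\kappa\tau^2/4\}$. Then
$\min u\circ\tilde\gamma>c_*$, a contradiction.
\end{proof}

Let $d_L$ be the intrinsic distance on $L$. For small $r>0$, every
closed $d_L$-ball of radius $r$ lies in a plaque, within a fixed
compact part of one of finitely many charts. There $d_L$ and
${\rm dist}$ are uniformly comparable. So there is
$\varepsilon\in(0,\pi/2)$ such that
$$d_L(x,y)=r\quad\Longrightarrow\quad{\rm dist}(x,y)>\varepsilon .$$
By Lemma \ref{connected}, the set
$\{(x,y)\in L\times L\ \vert\ {\rm dist}(x,y)<\varepsilon\}$ is
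connected. On it the continuous function $d_L$ takes the value $0$ and
omits the value $r$, hence it is smaller than $r$.

Since $\C P^n$ is covered by finitely many balls of radius
$\varepsilon/2$, the leaf $L$ is covered by finitely many $d_L$-balls
of radius $r$. Being complete, $L$ is compact. It is then an embedded
submanifold, algebraic by Chow's theorem. Two subvarieties of dimension
$m>n/2$ always meet, so $M$ has only one leaf. This proves Theorem
\ref{thm3}.

\section{Some more remarks}

Condition (P) in Theorem \ref{thm1} cannot be replaced by the
corresponding weak inequality, nor by the positivity of the full trace
$\lambda_1+\dots+\lambda_{n-1}$. Indeed, the flat $\C P^1$-bundle
defined by the uniformisation of a curve of genus at least two contains
a Levi-flat circle bundle with $\Theta>0$; this well known example is
recalled in \cite[\S 1]{Bri1}. Its product with a compact K\"ahler
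manifold has eigenvalues $(0,\dots,0,\lambda)$ with $\lambda>0$.

We turn to the K\"ahler hypothesis, and prove Theorem \ref{thm2}. For
$n=2$ the construction below gives the Inoue-Hirzebruch surfaces, whose
Levi-flat hypersurface is classical. Higher dimensional analogues of
these surfaces were studied by Sankaran \cite{San}. What we add is the
observation that the normal bundle is positive in every dimension.

\begin{example}{\rm
Let $\mathbb K$ be a totally real number field of degree $n$, with
embeddings $\xi\mapsto\xi^{(i)}$. Let $\mathfrak o$ be its ring of
integers and $E$ its group of totally positive units. The group
$\Gamma=\mathfrak o\rtimes E$ acts on ${\mathbb H}^{n-1}\times\C$,
where $\mathbb H$ is the upper half plane, by
$$z_i\mapsto\epsilon^{(i)}z_i+\xi^{(i)},\qquad\epsilon\in E,\quad
\xi\in\mathfrak o .$$
Set $y_i={\rm Im}\,z_i$. The function $\rho=y_1\cdots y_n$ is
invariant, because $\prod_i\epsilon^{(i)}=1$. The group $\mathfrak o$
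acts on the real parts as a lattice of $\R^n$. By Dirichlet's unit
theorem, $E$ acts on $(\log y_1,\dots,\log y_{n-1})$ as a lattice of
$\R^{n-1}$. Hence the action of $\Gamma$ is free and properly
discontinuous, and on the quotient manifold $Y$ the function
$\rho:Y\to\R$ is a proper submersion. Its fibres are bundles of real
$n$-tori over a real $(n-1)$-torus.

The compact real analytic hypersurface $M=\{\rho=0\}=\{y_n=0\}$ is
invariant by the foliation $\F$ given by $dz_n=0$. The formula
$$\|\partial/\partial z_n\|^2=(y_1\cdots y_{n-1})^2\,e^{-\rho^2}$$
defines a $\Gamma$-invariant metric on $N_\F$. At the points of $M$ its
curvature is
$$\sum_{i=1}^{n-1}\frac{{\rm i}\,dz_i\wedge d\bar z_i}{2y_i^2}
+\frac{(y_1\cdots y_{n-1})^2}{2}\,{\rm i}\,dz_n\wedge d\bar z_n ,$$
so it is positive on a neighbourhood of $M$.

It remains to compactify $Y$. The part $\{\rho>0\}$ is
${\mathbb H}^n/\Gamma$. Multiplication by an element
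$\xi_0\in\mathbb K$ with signs $(+,\dots,+,-)$ identifies the part
$\{\rho<0\}$ with ${\mathbb H}^n/(\xi_0\mathfrak o\rtimes E)$. Thus the
two ends $\rho\to\pm\infty$ are Hilbert modular cusps. Adding one point
to each of them gives a compact normal complex space
\cite[Ch.~II]{Gee}. A resolution of these two points is the manifold
required in Theorem \ref{thm2}.}
\end{example}

The proofs in \cite{Bri1} and \cite{Bri2} reduce the problem to the
K\"ahler case. They do so by extending CR sections of high powers of
$N$ to holomorphic sections near $M$, which then embed a neighbourhood
of $M$ in a projective space. This is what fails in the Example:
{\it for $l\ge 1$, the bundle $N_\F^{\otimes l}$ has no nonzero
holomorphic section near $M$}.

Indeed, such a section is an $\mathfrak o$-periodic holomorphic
function $F$ on a connected tube $\{|\rho|<\varepsilon\}$, with
$F(\epsilon z)=(\epsilon^{(n)})^lF(z)$. Expand it as
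$\sum c_\xi\exp(2\pi{\rm i}\sum_i\xi^{(i)}z_i)$, with $\xi$ in the dual
lattice of $\mathfrak o$ in $\mathbb K$. Then
$c_{\epsilon\xi}=(\epsilon^{(n)})^{-l}c_\xi$, and in particular
$c_0=0$. Given $\xi\ne 0$, choose a point of the tube with
$\xi^{(n)}y_n<0$, and a unit with $\epsilon^{(i)}<1$ for all $i<n$. At
that point the terms of index $\epsilon^\nu\xi$ are unbounded as
$\nu\to+\infty$, unless $c_\xi=0$.

The Example is transversely affine, and this is no accident. If
$\Theta>0$, Proposition \ref{prop2} applies with $\omega=\Theta$. So in
{\it any} complex manifold of dimension at least three, a closed $C^2$
Levi-flat hypersurface, or a minimal set of type (a), is transversely
affine as soon as its normal bundle is leafwise positive. It would be
interesting to classify them.

Finally, Theorems \ref{thm1} and \ref{thm3} suggest that in a compact
K\"ahler manifold of dimension $n\ge 3$ every lamination of dimension
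$n-1$ with $\Theta>0$ is a compact complex hypersurface. We have not
proved this. Section 2 holds in that generality, but Section 3 uses two
derivatives of the holonomy.

\begin{thebibliography}{Bru2}

\bibitem[ABi]{ABi} M. Adachi, S. Biard, {\it On Levi flat hypersurfaces
with transversely affine foliation}, arXiv:2011.06379.

\bibitem[AB]{AB} M. Adachi, J. Brinkschulte, {\it Dynamical aspects of
foliations with ample normal bundle}, arXiv:2105.10226.

\bibitem[BF]{BF} D. E. Barrett, J. E. Forn\ae ss, {\it On the
smoothness of Levi-foliations}, Publ. Mat. 32 (1988).

\bibitem[Bar]{Bar} W. Barth, {\it Der Abstand von einer algebraischen
Mannigfaltigkeit im komplex-projektiven Raum}, Math. Ann. 187 (1970).

\bibitem[BI]{BI} S. Biard, A. Iordan, {\it Nonexistence of Levi flat
hypersurfaces with positive normal bundle in compact K\"ahler manifolds
of dimension $\ge 3$}, arXiv:1406.5712.

\bibitem[Bri1]{Bri1} J. Brinkschulte, {\it On the normal bundle of
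Levi-flat real hypersurfaces}, Math. Ann. 375 (2019); arXiv:1804.06884.

\bibitem[Bri2]{Bri2} J. Brinkschulte, {\it On holomorphic foliations
admitting invariant CR manifolds}, arXiv:1910.01930.

\bibitem[Bru1]{Bru1} M. Brunella, {\it On the dynamics of codimension
one holomorphic foliations with ample normal bundle}, Indiana Univ.
Math. J. 57 (2008); arXiv:0706.1546.

\bibitem[Bru2]{Bru2} M. Brunella, {\it Codimension one foliations on
complex tori}, Ann. Fac. Sci. Toulouse Math. 19 (2010).

\bibitem[Can]{Can} C. Canales Gonz\'alez, {\it Levi-flat hypersurfaces
and their complement in complex surfaces}, arXiv:1609.07808.

\bibitem[CS]{CS} J. Cao, M.-C. Shaw, {\it The $\db$-Cauchy problem and
nonexistence of Lipschitz Levi-flat hypersurfaces in $\C P^n$ with
$n\ge 3$}, Math. Z. 256 (2007).

\bibitem[Dem]{Dem} J.-P. Demailly, {\it Complex analytic and
differential geometry}, Institut Fourier, Grenoble, 2012.

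\bibitem[DF]{DF} H. Donnelly, C. Fefferman, {\it $L^2$-cohomology and
index theorem for the Bergman metric}, Ann. of Math. 118 (1983).

\bibitem[FG]{FG} G. Fang, N. Ghoussoub, {\it Morse-type information on
Palais-Smale sequences obtained by min-max principles}, Comm. Pure
Appl. Math. 47 (1994).

\bibitem[FSW]{FSW} J. E. Forn\ae ss, N. Sibony, E. F. Wold, {\it
Examples of minimal laminations and associated currents},
arXiv:1002.2779.

\bibitem[FH]{FH} W. Fulton, J. Hansen, {\it A connectedness theorem for
projective varieties, with applications to intersections and
singularities of mappings}, Ann. of Math. 110 (1979).

\bibitem[Gee]{Gee} G. van der Geer, {\it Hilbert modular surfaces},
Springer, 1988.

\bibitem[GR]{GR} H. Grauert, O. Riemenschneider, {\it K\"ahlersche
Mannigfaltigkeiten mit hyper-$q$-konvexem Rand}, in: Problems in
Analysis, Princeton Univ. Press, 1970.

\bibitem[Gro]{Gro} M. Gromov, {\it K\"ahler hyperbolicity and
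$L_2$-Hodge theory}, J. Differential Geom. 33 (1991).

\bibitem[Lin]{Lin} A. Lins Neto, {\it A note on projective Levi flats
and minimal sets of algebraic foliations}, Ann. Inst. Fourier 49
(1999).

\bibitem[NW]{NW} L. Ni, J. Wolfson, {\it The Lefschetz theorem for CR
submanifolds and the nonexistence of real analytic Levi flat
submanifolds}, Comm. Anal. Geom. 11 (2003).

\bibitem[Ohs]{Ohs} T. Ohsawa, {\it Nonexistence of certain Levi flat
hypersurfaces in K\"ahler manifolds from the viewpoint of positive
normal bundles}, Publ. Res. Inst. Math. Sci. 49 (2013).

\bibitem[Pat]{Pat} S. J. Patterson, {\it The limit set of a Fuchsian
group}, Acta Math. 136 (1976).

\bibitem[San]{San} G. K. Sankaran, {\it A class of non-K\"ahler
manifolds}, T\^ohoku Math. J. 41 (1989).

\bibitem[Siu]{Siu} Y.-T. Siu, {\it Nonexistence of smooth Levi-flat
hypersurfaces in complex projective spaces of dimension $\ge 3$}, Ann.
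of Math. 151 (2000).

\bibitem[Sul]{Sul} D. Sullivan, {\it Conformal dynamical systems}, in:
Geometric Dynamics, Lecture Notes in Math. 1007, Springer, 1983.

\end{thebibliography}

\end{document}
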